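# Near-Optimal Sum-of-Squares Bounds for Planted Clique via Decoupling

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that for every fixed $d$, the degree-$2d$ sum-of-squares relaxation for the clique number of $G(n,1/2)$ has value at least $c_d\sqrt{n/\log n}$ with high probability. This is within a factor $O_d(\sqrt{\log n})$ of the spectral upper bound. To our knowledge, a polylogarithmic gap was known only up to degree four, while the bound of Barak et al. for higher degrees loses a factor $2^{O(\sqrt{d\log n})}$.

The moments we construct are polynomials of constant degree in the graph, selected by an isoperimetric condition. To prove positivity, we apply the decoupling recursion used by Tulsiani and Wu for norm bounds to a fixed test vector. This replaces the usual analysis of intersection terms by a short induction on the size of a vertex separator.

## 1 Introduction

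For a uniformly random graph $G$ on the vertex set $[n]$, consider the task of certifying that $G$ has no large clique. The degree-$2d$ sum-of-squares (SoS) relaxation searches for numbers $y_S$, indexed by sets of at most $2d$ vertices, such that

$$
y_\emptyset=1,\qquad y_S=0\ \text{ unless $S$ is a clique},\qquad \mathbf M:=(y_{I\cup J})_{|I|,|J|\le d}\succeq 0. \tag{1}
$$

Its value $\mathrm{sos}_{2d}(G)$ is the maximum of $\sum_i y_{\{i\}}$ subject to (1).

The largest clique of $G$ has about $2\log_2 n$ vertices, whereas known polynomial-time algorithms find a planted clique only when it has $\Omega(\sqrt n)$ vertices [AKS98]. The relaxation has value $\Theta(\sqrt n)$ at degree two [Juh82], and the value can only decrease with the degree. We ask how far below $\sqrt n$ a larger constant degree can go. For the weaker Lovász–Schrijver hierarchy, a constant number of rounds gains only a constant factor [FK03].

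**Explicit moment matrices.** The first SoS lower bounds used moments that depend on little more than whether $S$ is a clique. They gave about $n^{1/2d}$ in general [MPW15] and $\widetilde\Omega(n^{1/3})$ at degree four [DM15]. An observation of Kelner shows that such moments cannot reach $\sqrt n$. Hopkins, Kothari, Potechin, Raghavendra and Schramm [HKP+18] added a correction term and obtained $\sqrt n/\mathrm{polylog}(n)$ at degree four.

**Pseudo-calibration.** Barak, Hopkins, Kelner, Kothari, Moitra and Potechin [BHK+19] found a systematic choice of corrections, and proved

$$
\mathrm{sos}_{2d}(G)\ \ge\ n^{1/2-O(\sqrt{d/\log n})}.
$$

Their method was later extended to the exact constraint on the clique size [Pan21], to other certification problems [PR20], and to multiple planted cliques [MR26]. Sharper bounds are known for independent sets in sparse random graphs [JPR+21, KPX24]. For $G(n,1/2)$, whether the loss can be made polylogarithmic at every constant degree has, to our knowledge, remained open.

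Informally, the loss comes from truncation. For clique size $\eta\sqrt n$, the pseudo-calibrated moments are a series over graphs. There are about $2^{v^2/2}$ graphs on $v$ vertices, each damped by $\eta^v$, so the series has to be cut at $v\approx\log(1/\eta)$. The terms at the cut must also be smaller than $n^{-O(d)}$, which forces $\log^2(1/\eta)\gtrsim d\log n$.

**Graph matrices and decoupling.** The terms of this series are *graph matrices*, whose norms are governed by minimum vertex separators [AMP21] (see [XFQT26] for recent refinements). Tulsiani and Wu [TW24] derive such bounds by decoupling. A random partition of the vertices makes the matrix linear in each of several independent arrays. A linear matrix inequality then removes the arrays one at a time, moving each to the rows or to the columns. A related theory is developed in [BLNvH25].

Norm bounds alone do not give positivity, since many terms of $\mathbf M$ are far larger than its diagonal. One has to factor these terms, and control the *intersection terms* that appear when the factors share vertices. We use decoupling for this step as well.

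### Methods and results: a technical overview

Our main result is the following.

**Theorem 1.1 (Restatement of Theorem 6.3).** *For every $d\ge1$ there is $c_d>0$ such that, with probability $1-O_d(n^{-2})$ over $G\sim G(n,1/2)$,*

$$
\mathrm{sos}_{2d}(G)\ \ge\ c_d\sqrt{n/\log n}.
$$

We treat $d$ as fixed and do not estimate $c_d$. As in [BHK+19], the clique size is the objective and not an equality constraint. We do not know whether the factor $\sqrt{\log n}$ can be removed.

The proof has three ingredients.

**An isoperimetric truncation.** Following [BHK+19], we cut each graph in the series at a minimum separator, producing a *left shape*. Positivity requires that whenever two left shapes occur, the graph obtained by gluing them also occurs. Truncating by size violates this. We instead keep a graph when each set $Y$ of internal vertices satisfies

$$
|Y|\ \le\ 2^{|N(Y)|}-|N(Y)|-1.
$$

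This class is closed under both cutting and gluing, and its relevant members have fewer than $4^d$ vertices. There is therefore no truncation error.

**Strictly positive coefficients.** As in [PR20], the main term is governed by matrices of coefficients indexed by left shapes. We take the coefficients to be weighted homomorphism counts into a small random graph with auxiliary vertex types. Such counts have positive semidefinite gluing matrices [FLS07], and the randomness makes the resulting form strictly positive.

To state the consequence, fix a test vector $\mathbf x$. Applying the graph matrix of a left shape $\sigma$ to $\mathbf x$ gives a vector $\Phi_\sigma$. Let $Q$ be the largest suitably normalized length of these vectors. Then the main term of $\mathbf x^{\mathsf T}\mathbf M\mathbf x$ is $\Omega_d(Q^2)$.

**Decoupling against the test vector.** Every other term is bounded in terms of the same $Q$. We decouple a shape by sending its left part into a random half of $[n]$ and the remainder into the other half. The remainder is handled by its norm. The left part becomes a random restriction of $\Phi_\sigma$, whose second moment is controlled by copies of $\sigma$ with additional vertices moved to the output. This move strictly increases the minimum separator, so the recursion stops after at most $d$ steps.

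### A first example: the correction at degree four

Let $G_{ij}=\pm1$ according to whether $ij$ is an edge, and let $\sigma$ be the path $a-j-b$ with inputs $a,b$ and output $j$. Up to a constant,

$$
\Phi_\sigma(j)=\sum_{\{a,b\}}x_{\{a,b\}}G_{aj}G_{bj}.
$$

The clique constraints force this shape to appear off the diagonal of $\mathbf M$. The uncorrected moments contain no multiple of $\|\Phi_\sigma\|^2$ to balance it, which is the obstruction found by Kelner. Gluing two copies of $\sigma$ gives a star with four leaves, the correction used in [HKP+18]. Our truncation keeps the star, since its one internal vertex has four neighbors.

The star does not contribute exactly $\|\Phi_\sigma\|^2$, because its leaves must be distinct. By inclusion–exclusion, the difference involves the vectors obtained by also making $a$ (or both $a$ and $b$) an output. For these shapes the minimum separator has size two instead of one, and this makes the difference polynomially smaller than $Q^2$.

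## 2 Preliminaries and Notation

**The random graph.** The variables $G_e$, $e\in\binom{[n]}2$, are independent uniform signs, with $G_e=1$ when $e$ is an edge. For a set $E$ of pairs, let $\chi_E=\prod_{e\in E}G_e$.

**Shapes and separators.** A *shape* $\rho=(V,E,A,D)$ consists of a finite simple graph $(V,E)$, a *source* $A\subseteq V$ with $|A|\le d$, and an *end* $D$. The end is an ordered tuple of distinct vertices, which we also view as a set. The source and end may overlap, and vertices outside $A\cup D$ are *internal*. Isomorphisms preserve the source and the ordered end. We write $\mathrm{aut}(\rho)$ for the number of automorphisms.

A *separator* is a set of vertices meeting every path from $A$ to $D$, including paths with a single vertex. Its minimum size is $s(\rho)$, and $s(\rho)\le|A|\le d$. By Menger's theorem there are $s(\rho)$ vertex-disjoint paths from $A$ to $D$. For $Y\subseteq V$, let $N(Y)$ be the set of vertices outside $Y$ with a neighbor in $Y$.

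**Features.** A *test vector* is a real vector $\mathbf x=(x_I)_{|I|\le d}$ supported on the cliques of $G$. It may depend on $G$. For an injection $\varphi:V\to[n]$, put

$$
a_\rho(\varphi)=x_{\varphi(A)}\,\chi_{\varphi(E)},\qquad \Phi_\rho(\mathbf i)=\sum_{\varphi:\ \varphi(D)=\mathbf i}a_\rho(\varphi).
$$

We call the vector $\Phi_\rho$ the *feature* of $\rho$. All sums over $\varphi$ range over injections.

For a nonempty tuple $J$ of distinct vertices of $V\setminus D$, let $\rho+J$ be the same shape with end $(D,J)$. We say that $J$ has been *pinned*. Pinning cannot decrease $s$.

**Matrix norms.** We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_q$ for the Schatten norm. We use the noncommutative Khintchine inequality [LP86], [Pis03, §9.8]. It states that for $q\ge2$, matrices $\mathbf B_i$ of equal dimensions, and independent uniform signs $\varepsilon_i$,

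$$
\Big(\mathbb E\Big\|\sum_i\varepsilon_i\mathbf B_i\Big\|_q^q\Big)^{1/q}\le C\sqrt q\,\Big(\big\|[\mathbf B_1\ \cdots\ \mathbf B_m]\big\|_q+\big\|[\mathbf B_1^{\mathsf T}\ \cdots\ \mathbf B_m^{\mathsf T}]\big\|_q\Big), \tag{2}
$$

where $C$ is an absolute constant.

**Constants.** In all estimates, shapes have at most $4^d$ vertices, so there are finitely many up to isomorphism. The notations $\lesssim$ and $O(\cdot)$ hide constants depending only on $d$, and $n$ is large in terms of $d$.

## 3 Decoupling Inequalities

Let $\gamma=(V,E,C,D)$ be a shape whose source $C$ is also ordered. For $P\subseteq[n]$, define the restricted graph matrix

$$
\mathbf M^P_\gamma[\mathbf i,\mathbf j]=\sum_{\substack{\varphi:\ \varphi(V)\subseteq P\\ \varphi(C)=\mathbf i,\ \varphi(D)=\mathbf j}}\chi_{\varphi(E)}.
$$

Bounds of the following form are known [AMP21]. We give a proof by the recursion of [TW24], since we need the restriction to $P$ and the exact power of the logarithm.

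**Lemma 3.1 (Graph Matrix Norms).** *Suppose $\gamma$ has no isolated internal vertex, and let $q=2\lceil\log n\rceil$. For every fixed $P$,*

$$
\big(\mathbb E_G\|\mathbf M_\gamma^P\|^q\big)^{1/q}\lesssim(n\log n)^{(|V|-s(\gamma))/2}.
$$

*Proof.* Assume $V\neq\emptyset$ and write $s=s(\gamma)$. Color each element of $[n]$ with an independent uniform element of $V$. Let $\mathbf M'$ keep only those $\varphi$ that send every $v\in V$ to an element of color $v$. Then $\mathbf M_\gamma^P$ is $|V|^{|V|}$ times the average of $\mathbf M'$. By Jensen's inequality, it suffices to bound $\mathbf M'$ for a fixed coloring. Different edges of $\gamma$ now read disjoint arrays of signs.

Take $s$ disjoint paths from $C$ to $D$. Let $E_0$ consist of their edges, together with one edge at each internal vertex that lies on none of them. Then $|E_0|\le|V|-s$.

Condition on the arrays of the edges outside $E_0$, and apply (2) to the arrays of $E_0$ one at a time. This costs a factor $O(q^{|E_0|/2})$ and leaves one matrix for each partition $E_0=E_{\rm row}\sqcup E_{\rm col}$. Its row index records the images of $C$ and of the edges in $E_{\rm row}$. Its column index records the images of $D$ and of the edges in $E_{\rm col}$.

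Let $R$ and $K$ be the sets of vertices recorded by rows and by columns. We have $R\cup K=V$, so all entries lie in $\{0,\pm1\}$. A row has at most $n^{|V\setminus R|}$ nonzero entries, and a column has at most $n^{|V\setminus K|}$. By the Schur test, the operator norm is at most $n^{(|V|-|R\cap K|)/2}$.

On each of the $s$ paths, the last vertex in $R$ also lies in $K$. Indeed, either it belongs to $D$, or the next edge belongs to $E_{\rm col}$. Thus $|R\cap K|\ge s$. Finally, the rank is at most $n^{|V|}$, so the Schatten $q$-norm is within a constant factor of the operator norm. ∎

**Corollary 3.2.** *Let $P$ be a uniformly random subset of $[n]$. There is an event $\mathcal E$ for $G$, of probability $1-O(n^{-2})$, on which every $\gamma$ as in Lemma 3.1 satisfies*

$$
\big(\mathbb E_P\|\mathbf M_\gamma^P\|^2\big)^{1/2}\lesssim(n\log n)^{(|V|-s(\gamma))/2}.
$$

*Proof.* The $q$-th power of the left side is at most $\mathbb E_P\|\mathbf M^P_\gamma\|^q$. Take the expectation over $G$ and apply Markov's inequality. The bound of Lemma 3.1 is exceeded by a factor $e$ with probability at most $e^{-q}\le n^{-2}$. Now take a union bound over $\gamma$. ∎

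### 3.1 Decoupling Against a Test Vector

Fix $G$ and a test vector. For a shape $\rho=(V,E,A,D)$, let $\Phi^P_\rho$ be the feature restricted to injections with $\varphi(V\setminus D)\subseteq P$. For nonempty $F\subseteq[n]$, define

$$
\Psi_\rho(\mathbf i,F)=\sum_{\substack{\varphi:\ \varphi(D)=\mathbf i\\ F\subseteq\varphi(V\setminus D)}}a_\rho(\varphi).
$$

If $\mathbf f$ lists $F$ in increasing order, then $\Psi_\rho(\mathbf i,F)=\sum_{J:|J|=|F|}\Phi_{\rho+J}(\mathbf i,\mathbf f)$. Hence

$$
\|\Psi_\rho\|\lesssim\max_J\|\Phi_{\rho+J}\|, \tag{3}
$$

where both sides are zero if $V=D$.

**Lemma 3.3 (Overlaps).**

*(a) For a uniformly random $P$, we have $\mathbb E_P\|\Phi_\rho^P\|^2\le\|\Phi_\rho\|^2+\|\Psi_\rho\|^2$.*

*(b) Let $\rho,\rho'$ have ends $D,D'$ of equal length. Let $\Sigma$ be the sum of $a_\rho(\varphi)a_{\rho'}(\varphi')$ over all pairs with $\varphi(D)=\varphi'(D')$ whose images are otherwise disjoint. Then*

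$$
\big|\Sigma-\langle\Phi_\rho,\Phi_{\rho'}\rangle\big|\le\|\Psi_\rho\|\,\|\Psi_{\rho'}\|.
$$

*Proof.* For (a), put $X=V\setminus D$. The probability that $P$ contains both $\varphi(X)$ and $\varphi'(X)$ is

$$
4^{-|X|}\,2^{|\varphi(X)\cap\varphi'(X)|}=4^{-|X|}\sum_{F\subseteq[n]}\mathbf 1[F\subseteq\varphi(X)]\,\mathbf 1[F\subseteq\varphi'(X)].
$$

Expanding the square gives $\mathbb E_P\|\Phi^P_\rho\|^2=4^{-|X|}(\|\Phi_\rho\|^2+\|\Psi_\rho\|^2)$.

For (b), the indicator that two sets are disjoint equals $\sum_F(-1)^{|F|}$, summed over their common subsets $F$. The term $F=\emptyset$ gives $\langle\Phi_\rho,\Phi_{\rho'}\rangle$. The other terms give $\sum_{\mathbf i,F}(-1)^{|F|}\Psi_\rho(\mathbf i,F)\Psi_{\rho'}(\mathbf i,F)$, and we apply Cauchy–Schwarz. ∎

## 4 Admissible Shapes

Let $g(m)=2^m-m-1$. This function is nondecreasing on the nonnegative integers, $g(0)=g(1)=0$, and

$$
g(m)=2g(m-1)+m-1\qquad(m\ge1). \tag{4}
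$$

**Definition 4.1 (Admissibility).** A graph $(V,E)$ is *admissible with boundary* $S\subseteq V$ if $|Y|\le g(|N(Y)|)$ for every $Y\subseteq V\setminus S$. A shape is *admissible* if it is admissible with boundary $A\cup D$.

Admissibility does not depend on the edges inside the boundary, is preserved by pinning, and excludes isolated internal vertices. Taking $Y=V\setminus S$ gives $|V|\le|S|+g(|S|)$. In particular, $|V|<4^d$ when $|S|\le2d$, and $V=S$ when $|S|\le1$.

The next notion is that of [BHK+19].

**Definition 4.2 (Left Shape).** A shape $\sigma=(V,E,A,C)$ is a *left shape* if:

1. $C$ is the only separator of size at most $|C|$;
2. every vertex of $X=V\setminus C$ is joined to $A$ by a path inside $X$;
3. no edge lies inside $C$.

Let $\mathcal L$ be the finite set of isomorphism types of admissible left shapes, and let $\mathcal L_s$ consist of those with $|C|=s$.

**Claim 4.3 (Expansion).** *Let $\sigma=(V,E,A,C)$ be a left shape.*

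*(a) We have $s(\sigma+J)>s(\sigma)$ for every $J$.*

*(b) We have $|N(Y)\setminus C|\ge|Y\cap C|+1$ for every nonempty $Y\subseteq V\setminus A$.*

*Proof.* A separator of $\sigma+J$ is a separator of $\sigma$. If it has at most $|C|$ vertices, it equals $C$. But $C$ does not separate $J$ from $A$, by property 2. This proves (a).

For (b), the set $Z=(C\setminus Y)\cup N(Y)$ is a separator, since a path from $A$ into $Y$ passes through $N(Y)$. If $Y$ meets $C$, then $Z$ omits a vertex of $C$. Otherwise $N(Y)$ contains a vertex of $X$, by property 2. In both cases $Z\ne C$, so $|Z|>|C|$, which is the claim. ∎

For a separator $C$ of a shape $\rho$, let $X(C)$ be the set of vertices reachable from $A\setminus C$ by paths avoiding $C$.

**Lemma 4.4 (Cutting).** *Let $\rho=(V,E,A,D)$ be a shape. Choose a minimum separator $C$ for which $X=X(C)$ is smallest, and order it arbitrarily. Define*

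$$
\sigma=\big(X\cup C,\ \{e\in E:e\cap X\ne\emptyset\},\ A,\ C\big),\qquad \gamma=\big(V\setminus X,\ \{e\in E:e\cap X=\emptyset\},\ C,\ D\big).
$$

*Then $\sigma$ is a left shape and $s(\sigma)=s(\gamma)=s(\rho)$. If $\rho$ is admissible, so are $\sigma$ and $\gamma$.*

*Proof.* Note that $A\subseteq X\cup C$, $D\cap X=\emptyset$ and $N(X)\subseteq C$. Properties 2 and 3 hold by construction.

Suppose $C_1\neq C$ is a separator of $\sigma$ with $|C_1|\le|C|$. Every path from $A$ to $D$ begins with a path of $\sigma$ from $A$ to $C$, so $C_1$ is a minimum separator of $\rho$. Thus $|C_1|=|C|$, and $C_1$ contains a vertex of $X$. A path from $A$ avoiding $C_1$ cannot reach $C$, so $X(C_1)\subseteq X\setminus C_1$. This contradicts the choice of $C$, and property 1 follows.

Every path from $A$ to $D$ also ends with a path of $\gamma$ from $C$ to $D$. Hence $s(\gamma)\ge s(\rho)$, and equality holds because $C$ is a separator of $\gamma$.

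Finally, an internal vertex of $\sigma$ or $\gamma$ is internal in $\rho$ and has the same neighbors there. This gives admissibility. ∎

We fix one such cut for each shape. We call $\sigma$ the *left part* of $\rho$, and write $r(\rho)=|V|-|V(\sigma)|$ for the number of vertices outside it.

Conversely, let $\sigma,\sigma'$ be left shapes with sources $A,B$ and ends of length $s$, and let $H\subseteq\binom{[s]}2$. The *gluing* $\sigma\circ_H\sigma'$ is formed by identifying the two ends into a single tuple $C$ and adding the edges $H$ on $C$. Its source is $A$ and its end is $B$, in any order.

**Lemma 4.5 (Gluing).** *Let $\alpha=\sigma\circ_H\sigma'$.*

*(a) The set $C$ is the unique minimum separator of $\alpha$.*

*(b) The shape $\alpha$ is admissible if and only if $\sigma$ and $\sigma'$ are.*

*Proof.* Write $X=V(\sigma)\setminus C$ and $X'=V(\sigma')\setminus C$.

(a) Menger's theorem in each half gives $s$ disjoint paths from $A$ to $B$, one through each vertex of $C$. So $C$ is a minimum separator, and any minimum separator $Z$ consists of one vertex from each path.

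Form $Z_1$ from $Z$ by replacing each vertex outside $X$ by the vertex of $C$ on its path. Suppose some path in $\sigma$ from $A$ to $C$ avoids $Z_1$, and stop it at its first vertex $c\in C$. Since $c\notin Z_1$, the vertex of $Z$ on the Menger path through $c$ lies in $X$. We can therefore continue along that path from $c$ to $B$ and avoid $Z$ throughout, which is impossible.

Thus $Z_1$ is a separator of $\sigma$ of size $s$. It follows that $Z_1=C$, and so $Z\cap X=\emptyset$. By symmetry $Z\cap X'=\emptyset$, and hence $Z=C$.

(b) Internal vertices of either half are internal in $\alpha$ and have the same neighbors there. This proves one direction.

For the other, take a set $Y$ of internal vertices of $\alpha$. Split it as $Y_1\subseteq X$, $Y_0\subseteq C$ and $Y_2\subseteq X'$, and let $m=|N(Y)|$. If $Y=Y_1$ or $Y=Y_2$, the required bound is inherited from one half. Otherwise $Y_0\cup Y_1$ and $Y_0\cup Y_2$ are both nonempty.

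The set $N(Y)$ contains the two disjoint sets

$$
N_\sigma(Y_1)\setminus Y_0\qquad\text{and}\qquad N_{\sigma'}(Y_0\cup Y_2)\setminus C,
$$

where the subscript indicates the graph in which neighbors are taken. By Claim 4.3(b), the second set has at least $|Y_0|+1$ elements. Hence $|Y_0|\le m-1$ and $|N_\sigma(Y_1)|\le m-1$. Admissibility of $\sigma$ gives $|Y_1|\le g(m-1)$, and symmetrically $|Y_2|\le g(m-1)$. By (4), $|Y|\le g(m)$. ∎

## 5 The Separator Recursion

Throughout this section we fix a graph in the event $\mathcal E$, a test vector $\mathbf x$, and a number $p>0$ with

$$
\xi:=p\sqrt{n\log n}\le1.
$$

Define the normalized length of a feature, and its maximum over left shapes, by

$$
\ell(\rho)=p^{|V(\rho)|-s(\rho)/2}\,\|\Phi_\rho\|,\qquad Q=\max_{\sigma\in\mathcal L}\ell(\sigma).
$$

**Theorem 5.1 (Separator Recursion).** *Every admissible shape $\rho$ satisfies*

$$
\ell(\rho)\lesssim\xi^{r(\rho)}Q. \tag{5}
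$$

*Moreover, every $\sigma\in\mathcal L_s$ satisfies*

$$
p^{|V(\sigma)|-s/2}\,\|\Psi_\sigma\|\lesssim\sqrt p\,Q. \tag{6}
$$

*Proof.* We use downward induction on the separator size $s\le d$. Assume (5) for all shapes with separator size greater than $s$. This assumption is vacuous when $s=d$.

Let $\sigma\in\mathcal L_s$. Each $\sigma+J$ is admissible, and has separator size at least $s+1$ by Claim 4.3(a). By (3) and the induction hypothesis,

$$
p^{|V(\sigma)|-s/2}\|\Psi_\sigma\|\lesssim\sqrt p\,\max_J\ell(\sigma+J)\lesssim\sqrt p\,Q.
$$

This proves (6).

Now let $s(\rho)=s$, and cut $\rho$ into $\sigma$ and $\gamma$ by Lemma 4.4. For a uniformly random $P\subseteq[n]$, a given injection sends $X$ into $P$ and $V\setminus X$ into $P^c$ with probability $2^{-|V|}$. Conversely, take an injection of $\sigma$ sending $X$ into $P$, and an injection of $\gamma$ into $P^c$ that agrees with it on $C$. These always combine into an injection of $\rho$. Therefore

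$$
\Phi_\rho=2^{|V|}\ \mathbb E_P\Big[\big(\mathbf M_\gamma^{P^c}\big)^{\mathsf T}\,\Phi_\sigma^P\Big].
$$

The shape $\gamma$ has no isolated internal vertex, and $|V(\gamma)|-s(\gamma)=r(\rho)$. By Cauchy–Schwarz, Corollary 3.2 and Lemma 3.3(a),

$$
\|\Phi_\rho\|\lesssim(n\log n)^{r(\rho)/2}\big(\|\Phi_\sigma\|+\|\Psi_\sigma\|\big).
$$

Multiply by $p^{|V|-s/2}=p^{r(\rho)}\,p^{|V(\sigma)|-s/2}$ and use (6). This gives (5). ∎

We now pass to quadratic forms. For a shape $\alpha=(V,E,A,B)$ with $|B|\le d$, and for $\sigma\in\mathcal L_s$, let

$$
\mathcal A(\alpha)=p^{|V|}\sum_\varphi x_{\varphi(A)}\,x_{\varphi(B)}\,\chi_{\varphi(E)},\qquad z_\sigma=p^{|V(\sigma)|-s/2}\,\Phi_\sigma.
$$

Note that $\|z_\sigma\|=\ell(\sigma)$.

**Corollary 5.2 (Quadratic Forms).** *Let $\alpha$ be admissible, with $|B|\le d$.*

*(a) If $\alpha=\sigma\circ_H\sigma'$, then*

$$
\mathcal A(\alpha)=\sum_{\mathbf i}\chi_{\mathbf i(H)}\,z_\sigma(\mathbf i)\,z_{\sigma'}(\mathbf i)+O(\sqrt p\,Q^2).
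$$

*(b) If $\alpha$ is not a gluing of left shapes, then $|\mathcal A(\alpha)|\lesssim(\xi+\sqrt p)\,Q^2$.*

*Proof.* Cut $\alpha$ into $\sigma$ and $\gamma$. Let $\rho'$ be $\gamma$ read in the opposite direction, with source $B$ and end $C$. It is admissible, and $s(\rho')=s(\alpha)=:s$.

Since pinning does not decrease the separator size, (3) and (5) give

$$
p^{|V(\rho')|-s/2}\|\Psi_{\rho'}\|\lesssim Q.
$$

An injection of $\alpha$ is a pair of injections of $\sigma$ and $\rho'$ that agree on $C$ and are otherwise disjoint. Also $|V|=|V(\sigma)|+|V(\rho')|-s$. By Lemma 3.3(b) and (6),

$$
\mathcal A(\alpha)=p^{|V(\rho')|-s/2}\,\langle z_\sigma,\Phi_{\rho'}\rangle+O(\sqrt p\,Q^2). \tag{7}
$$

In case (a), Lemma 4.5(a) shows that the cut is made at the glued tuple. So $\rho'$ is $\sigma'$ with the edges $H$ added, and $\Phi_{\rho'}(\mathbf i)=\chi_{\mathbf i(H)}\Phi_{\sigma'}(\mathbf i)$.

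In case (b), the first term of (7) is at most $\ell(\sigma)\ell(\rho')\lesssim\xi^{r(\rho')}Q^2$ in absolute value. It remains to check that $r(\rho')\ge1$.

Suppose $r(\rho')=0$. Then the left part $\sigma'$ of $\rho'$, with end $C'$, contains every vertex of $\rho'$. No vertex of $C$ is reachable from $B$ while avoiding $C'$, so $C\subseteq C'$. The sizes are equal, so $C=C'$. Thus $\alpha$ is a gluing of $\sigma$ and $\sigma'$, a contradiction. ∎

## 6 Application to Planted Clique

### 6.1 The Moments

Let $T=T_0\sqcup T_1$ be a set of *types*, with $|T_0|=|T_1|=4^d$. We call the types in $T_0$ *visible* and those in $T_1$ *hidden*.

Give each type $\theta$ a weight $\pi(\theta)$, uniform in $[1,2]$. Give each unordered pair of types, possibly equal, a weight $w(\theta,\theta')$. This weight is $1$ if both types are visible, and is uniform in $[-\frac12,\frac12]$ otherwise. All random weights are independent.

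For a graph $(V,E)$ with boundary $S$, define the deterministic coefficient

$$
f(V,E,S)=\mathbb E_{\pi,w}\sum_{\substack{\lambda:V\to T\\ \lambda(S)\subseteq T_0}}\ \prod_{v\in V}\pi(\lambda(v))\prod_{uv\in E}w(\lambda(u),\lambda(v)).
$$

Here $\lambda$ need not be injective. For a shape $\alpha=(V,E,A,B)$, put $f(\alpha)=f(V,E,A\cup B)$. For $|S|\le2d$, set

$$
y_S=\sum_{\substack{(W,E):\ S\subseteq W\subseteq[n]\\ \text{admissible with boundary }S}}p^{|W|}\,f(W,E,S)\,\chi_E. \tag{8}
$$

**Claim 6.1.** *For every $G$, we have $y_\emptyset=1$ and $y_{\{i\}}\ge p$ for all $i$. Moreover, $y_S=0$ unless $S$ is a clique.*

*Proof.* If $|S|\le1$, the only admissible graph has $W=S$. Hence $y_\emptyset=1$ and $y_{\{i\}}=p\sum_{\theta\in T_0}\mathbb E\,\pi(\theta)\ge p$.

In general, edges inside $S$ affect neither admissibility nor $f$. Summing over them in (8) produces the factor $\prod_{e\in\binom S2}(1+G_e)$, which vanishes unless $S$ is a clique. ∎

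### 6.2 Positivity

For $\sigma=(V,E,A,C)\in\mathcal L_s$ and $\mathbf t\in T^s$, define

$$
h_\sigma(\mathbf t)=\sum_{\substack{\lambda:V\to T\\ \lambda(C)=\mathbf t,\ \lambda(A)\subseteq T_0}}\ \prod_{v\in V\setminus C}\pi(\lambda(v))\prod_{uv\in E}w(\lambda(u),\lambda(v)).
$$

This is a polynomial in the random weights, with nonnegative coefficients. Write $\pi(\mathbf t)=\prod_a\pi(t_a)$. Conditioning on the types of the glued tuple gives

$$
f(\sigma\circ_H\sigma')=\mathbb E_{\pi,w}\sum_{\mathbf t\in T^s}\pi(\mathbf t)\,h_\sigma(\mathbf t)\,h_{\sigma'}(\mathbf t)\prod_{ab\in H}w(t_a,t_b). \tag{9}
$$

For a tuple $\mathbf i$ of $s$ distinct vertices of $G$ and a vector $\zeta\in\mathbb R^{\mathcal L_s}$, let

$$
\mathcal B_{\mathbf i}(\zeta)=\mathbb E_{\pi,w}\sum_{\mathbf t\in T^s}\pi(\mathbf t)\prod_{a<b}\big(1+w(t_a,t_b)\,G_{i_ai_b}\big)\Big(\sum_{\sigma\in\mathcal L_s}\frac{h_\sigma(\mathbf t)\,\zeta_\sigma}{\mathrm{aut}(\sigma)}\Big)^2.
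$$

Every summand is nonnegative, because $|w|\le1$.

**Lemma 6.2 (Strict Positivity).** *There is $\kappa>0$, depending only on $d$, with the following property. For every $G$, test vector, $s\le d$ and $\mathbf i$, the vector $\zeta=(z_\sigma(\mathbf i))_{\sigma\in\mathcal L_s}$ satisfies $\mathcal B_{\mathbf i}(\zeta)\ge\kappa\|\zeta\|^2$.*

*Proof.* Since the test vector is supported on cliques, $\zeta$ satisfies two linear conditions:

- **(i)** $\zeta_\sigma=0$ unless the entries of $\mathbf i$ at the positions of $A\cap C$ form a clique.
- **(ii)** $\zeta_\sigma=\zeta_{\sigma'}$ if $\sigma$ and $\sigma'$ are isomorphic after deleting the edges inside their sources.

These conditions and the form $\mathcal B_{\mathbf i}$ depend only on the graph induced on $\mathbf i$, for which there are finitely many possibilities. By compactness, it suffices to show that $\mathcal B_{\mathbf i}(\zeta)>0$ for every nonzero $\zeta$ satisfying (i) and (ii).

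Among the shapes with $\zeta_\sigma\ne0$, choose $\sigma_0=(V_0,E_0,A_0,C_0)$ with the smallest source. Choose an injection $\lambda_0:V_0\to T$ that makes exactly the vertices of $A_0$ visible, and let $\mathbf t=\lambda_0(C_0)$. By (i), the visible positions of $\mathbf t$ form a clique in $\mathbf i$. Hence each factor $1+w(t_a,t_b)G_{i_ai_b}$ is at least $1/2$.

A nonzero polynomial in the random weights is nonzero almost surely. It is therefore enough to show that

$$
\sum_\sigma h_\sigma(\mathbf t)\,\zeta_\sigma/\mathrm{aut}(\sigma) \tag{10}
$$

is not the zero polynomial. Let $\mu$ be the monomial that $\lambda_0$ contributes to $h_{\sigma_0}(\mathbf t)$. Suppose a map $\lambda$ contributes the same monomial to $h_\sigma(\mathbf t)$, where $\sigma=(V,E,A,C)$ and $\zeta_\sigma\ne0$.

Comparing the $\pi$-variables shows that $\lambda$ maps $V\setminus C$ bijectively onto $\lambda_0(V_0\setminus C_0)$. Thus $\lambda_0^{-1}\lambda$ is a bijection from $V$ to $V_0$ that respects the ordered ends. It maps $A$ into $A_0$, since $\lambda(A)$ is visible. By the minimality of $|A_0|$, it maps $A$ onto $A_0$.

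Every edge not inside the source now contributes its own $w$-variable. Comparing these variables shows that $\sigma$ and $\sigma_0$ agree outside the edges inside their sources. By (ii), $\zeta_\sigma=\zeta_{\sigma_0}$.

All contributions to the coefficient of $\mu$ in (10) therefore have the same sign, and there is at least one. So this coefficient is nonzero. ∎

**Theorem 6.3.** *For every $d\ge1$ there is $c_d>0$ such that the following holds for $p=c_d/\sqrt{n\log n}$. With probability $1-O_d(n^{-2})$, the moments (8) satisfy (1). In particular,*

$$
\mathrm{sos}_{2d}(G)\ge c_d\sqrt{n/\log n}.
$$

*Proof.* By Claim 6.1, it remains to show that $\mathbf M\succeq0$ on the event $\mathcal E$. Rows and columns indexed by non-cliques vanish, so it suffices to consider test vectors $\mathbf x$. We have

$$
\mathbf x^{\mathsf T}\mathbf M\mathbf x=\sum_{(W,E,I,J)}p^{|W|}\,f(W,E,I\cup J)\,x_I\,x_J\,\chi_E,
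$$

where $|I|,|J|\le d$ and $(W,E)$ is admissible with boundary $I\cup J$. View each term as a shape with source $I$ and end $J$.

First consider the terms that are not gluings. Grouped by isomorphism type, they form a combination of boundedly many $\mathcal A(\alpha)$ with bounded coefficients. By Corollary 5.2(b), their total is $O((\xi+\sqrt p)Q^2)$.

Next consider the gluings. By Lemma 4.5(a), such a term determines its set $C$, and hence its two halves and the edges inside $C$. By Lemma 4.5(b), the halves range independently over admissible left shapes, subject only to being disjoint outside $C$. If $|C|=s$, there are $s!$ orderings of $C$. Each copy of $\sigma$ with a given ordered end is the image of $\mathrm{aut}(\sigma)$ injections. The gluings therefore contribute

$$
\sum_{s=0}^d\frac1{s!}\sum_{\sigma,\sigma'\in\mathcal L_s}\ \sum_{H\subseteq\binom{[s]}2}\frac{f(\sigma\circ_H\sigma')\,\mathcal A(\sigma\circ_H\sigma')}{\mathrm{aut}(\sigma)\,\mathrm{aut}(\sigma')}.
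$$

Substitute Corollary 5.2(a) and (9), and use the identity

$$
\sum_H\prod_{ab\in H}w(t_a,t_b)\,G_{i_ai_b}=\prod_{a<b}\big(1+w(t_a,t_b)\,G_{i_ai_b}\big).
$$

Up to an error $O(\sqrt p\,Q^2)$, the contribution of the gluings becomes

$$
\sum_{s=0}^d\frac1{s!}\sum_{\mathbf i}\mathcal B_{\mathbf i}\big((z_\sigma(\mathbf i))_\sigma\big)\ \ge\ \frac\kappa{d!}\sum_{\sigma\in\mathcal L}\ell(\sigma)^2\ \ge\ \frac\kappa{d!}\,Q^2,
$$

where the first inequality is Lemma 6.2.

Altogether, for a constant $C_d$ independent of $n$, $p$ and $\mathbf x$,

$$
\mathbf x^{\mathsf T}\mathbf M\mathbf x\ge\Big(\frac\kappa{d!}-C_d(\xi+\sqrt p)\Big)Q^2.
$$

Here $\xi=c_d$. Taking $c_d=\min\{1,\ \kappa/(2C_d\,d!)\}$ makes the right side nonnegative for large $n$. The objective value is at least $np=c_d\sqrt{n/\log n}$. ∎

Combining this with the degree-two bound $\mathrm{sos}_2(G)=O(\sqrt n)$ of [Juh82] determines the value at every constant degree, up to a factor $O_d(\sqrt{\log n})$.

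**Corollary 6.4.** *For every fixed $d$, with probability $1-o(1)$,*

$$
c_d\sqrt{n/\log n}\ \le\ \mathrm{sos}_{2d}(G)\ \le\ O(\sqrt n).
$$

*In particular, no constant-degree relaxation (1) certifies that $G(n,1/2)$ has clique number $o(\sqrt{n/\log n})$.*
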